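\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\La}{\Lambda}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newtheorem{thm}{Theorem}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\title[Scaling limit of elliptic IRF models]
{The scaling limit of the elliptic restricted IRF models and Zamolodchikov's flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We study the restricted IRF models of the elliptic quantum group
$E_{\tau,\eta}(sl_2)$, $2\eta=1/r$, on both sides of their multicritical point.
We prove that in the finite-size scaling limit the whole rescaled spectrum of
the transfer matrix converges, with multiplicities, and so does the partition
function on a torus. The lowest level is given by Al.~Zamolodchikov's
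thermodynamic Bethe ansatz equations. On one side of the critical point the
spectrum becomes scale invariant both at short and at long distances, and the
effective central charge decreases from $1-\frac6{r(r-1)}$ to
$1-\frac6{(r-1)(r-2)}$, as predicted for the renormalization group flow between
consecutive unitary minimal models.
\end{abstract}
\maketitle

\section{Introduction}
The transfer matrices of interaction-round-a-face (IRF) models come from
representations of the elliptic quantum group $E_{\tau,\eta}(sl_2)$. For a fixed
number $N$ of sites, Felder and Varchenko \cite{FV} constructed eigenvectors by
the algebraic Bethe ansatz. Much of the physical interest of such a solution lies
in the limit where $N$ grows while the elliptic curve degenerates. The spectrum
is then expected to become that of a quantum field theory on a circle.

The best known prediction concerns the restricted models of Andrews, Baxter and
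Forrester \cite{ABF}, where $2\eta=1/r$ and $t=e^{2\pi i\tau}$ is real. The point
$t=0$ corresponds \cite{Hu} to the unitary minimal model of central charge
\[
c_r=1-\frac6{r(r-1)}.
\]
For $t>0$ (regime III) the scaling limit should be massive. For $t<0$ (regime IV)
it should be the renormalization group flow from $c_r$ to $c_{r-1}$, found
perturbatively for large $r$ by A.~Zamolodchikov \cite{Z1} and by Ludwig and Cardy
\cite{LC}. For $r=5$ this is the flow from the tricritical to the critical Ising
model. Al.~Zamolodchikov \cite{Z2} conjectured integral equations for the ground
state energy along these flows.

These predictions have remained unproved. Pearce and Nienhuis \cite{PN} derived
the integral equations from the lattice, assuming that certain strips contain no
zeros of the eigenvalues. Pearce, Chim and Ahn \cite{PCA} treated excited states
for $r=5$, using numerically observed patterns of zeros. The rigorous results known
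to us on scaling limits of interacting Bethe ansatz models are at criticality. They
concern particular Bethe states of the XXZ chain \cite{Ko} and, recently, the
height function of the six-vertex model \cite{DKLM,ADHLM}.

In this paper we prove that the scaling limit of the entire spectrum exists, for
all $r\ge5$ and in both regimes (Theorem \ref{main}). We prove Al.~Zamolodchikov's
equations and the predicted flow of the central charge (Theorem \ref{ground}). We
also show that every excited level comes from a solution of the corresponding
functional equations (Theorem \ref{excited}). No hypothesis on Bethe roots or zeros
is made. We prove that the excited levels have limits at both ends of the massless
flow, but we do not identify these limits with Virasoro characters.

The method does not classify eigenvalues. We join chains of different lengths by
a continuous path, along which pairs of sites fuse to the trivial representation
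and $\tau$ changes. A conserved two-form shows that low levels hardly move along
this path. To control the errors we use that all eigenvalues are bounded for
complex values of the path parameter and real for real values.

We recall the model in Sect.~\ref{smodel} and state the results in
Sect.~\ref{sresults}. In Sect.~\ref{snorm} we normalize the eigenvalues, and in
Sect.~\ref{sground} we treat the largest one. The comparison of different lengths
is in Sect.~\ref{sscale}. The proofs of three lemmas used there, and of Theorem
\ref{excited}, are in Sect.~\ref{sproofs}.

\section{Restricted IRF models and transfer matrices}\label{smodel}
We fix an integer $r\ge5$ and set $n=r-3$. For $-1<t<1$ let
\[
[u]=\sin\frac{\pi u}r\prod_{m\ge1}\Bigl(1-2t^m\cos\frac{2\pi u}r+t^{2m}\Bigr).
\]
Heights take values in $\{1,\dots,r-1\}$. Consider a face with heights $a,b,c,d$,
read counterclockwise from the lower left corner. Its weight vanishes unless
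neighboring heights differ by $1$, and is otherwise
\[
W(a,b,c,d;u)=\begin{cases}
[1-u],& b\ne d,\\
\sqrt{[a][c]}\,[u]/[b],& a\ne c,\\
[1]\,[b+(a-b)u]/[b],& a=c,\ b=d.
\end{cases}
\]
These are the weights of \cite{ABF}. Up to a change of gauge and normalization
they are those of \cite{FV}. They are positive for $0<u<1$, and obey the
star-triangle relation and the crossing relation
\[
W(a,b,c,d;u)=\sqrt{\frac{[a][c]}{[b][d]}}\;W(d,c,b,a;1-u).
\]
For fixed $b,d$, the symmetric matrix $F(u)=(W(a,b,c,d;u))_{a,c}$ obeys $F(0)=[1]$
and the inversion relation $F(u)F(-u)=[1+u][1-u]$. Hence it is positive definite
for $-1<u<1$.

The number of sites $N$ is always even. Let $\mathcal H_N$ be the space of
functions on closed paths $(a_1,\dots,a_N)$ of heights, $|a_j-a_{j+1}|=1$,
$a_{N+1}=a_1$. The transfer matrix with inhomogeneities $z_1,\dots,z_N$ is
\[
T(z)_{a,b}=\prod_{j=1}^N
W\bigl(a_j,a_{j+1},b_{j+1},b_j;\tfrac12+\tfrac i\pi(z-z_j)\bigr).
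\]
Throughout we write $z=s+iy$, $f^{[k]}(z)=f(z+i\pi k/2)$ and $f^\pm=f^{[\pm1]}$. Let
\[
\theta(z)=-i\,[iz/\pi],\qquad \phi(z)=\prod_j\theta(z-z_j),\qquad
e^{-\ell}=|t|^{r/4}.
\]
For $t\ne0$ the zeros of $\theta$ form a lattice $\Gamma$. It is generated by
$i\pi r$ and $2\ell$ if $t>0$, and by $i\pi r$ and $2\ell+i\pi r/2$ if $t<0$.

We use the following standard result of the fusion procedure. Its proof is local,
so the inhomogeneities play no role.

\begin{thm}\label{fusion}\cite{DJMO,BR,KP}
There are entire, pairwise commuting matrix functions $T_0=\phi$, $T_1=T$,
$T_2,\dots,T_{n+1}$ such that, for $1\le j\le n$,
\begin{align}
T_j^+T_j^-&=T_0^{[j+1]}T_0^{[-j-1]}+T_{j-1}T_{j+1},\label{R1}\\
T_j^{\mp}\,T_1^{[\pm j]}&=T_0^{[\pm(j-1)]}T_{j+1}+T_0^{[\pm(j+1)]}T_{j-1}^{[\mp2]}.
\label{R2}
\end{align}
The ratios $T_j/\phi$ are $\Gamma$-periodic, and every joint eigenvalue obeys
$T_j^{[r]}=\pm T_{n+1-j}$.
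\end{thm}

From now on ``eigenvalue'' means joint eigenvalue of this family, counted with
algebraic multiplicity. We only need the following inhomogeneities: $k$ disjoint
pairs of adjacent sites carry $(-i\beta,i\beta)$, and the other $N-2k$ sites carry $0$.

\begin{lemma}\label{pairs}
(i) If $-\pi/2\le\beta\le\pi/2$, all eigenvalues $T_j(z)$ are real for real $z$.

(ii) If $\beta=\pi/2$, there is an invariant subspace isomorphic to
$\mathcal H_{N-2k}$, on which $T$ acts as $(\theta^{[2]}\theta^{[-2]})^k$ times the
homogeneous transfer matrix. It contains the image of $T(0)$.
\end{lemma}

For zero sites, the transfer matrix is the adjacency matrix of the heights.

\begin{proof}
(i) (Cf.\ \cite{MTV}.) Let $z$ be real. By crossing, $T(z)^*$ is the transfer matrix
with the two members of each pair exchanged. By the star-triangle relation it is
conjugate to $T(z)$ by a product of commuting matrices $F(\pm2\beta/\pi)$, acting on
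the middle heights of the pairs. For $|\beta|<\pi/2$ this product is positive
definite, so $T(z)$ has real spectrum. The endpoints follow by continuity, and the
other $T_j$ by \eqref{R2}.

(ii) The faces of a pair have parameters $u=iz/\pi$ and $u+1$. Let
\[
(\iota\psi)(\dots,a,a',a'',\dots)=\delta_{aa''}\sqrt{[a']/[a]}\;\psi(\dots,a,\dots).
\]
Crossing on the second face, followed by inversion, gives
$T\iota=[1+u][1-u]\,\iota T'$, where $T'$ is the transfer matrix without the pair.
Also $[1+u][1-u]=\theta^{[2]}\theta^{[-2]}$. At $u=0$ the product of the two faces
vanishes unless $a=a''$, and depends on $a'$ only through $\sqrt{[a']}$. Apply this
to every pair.
\end{proof}

\section{The scaling limit}\label{sresults}
In this section all $z_j=0$. Then $T(0)$ is the real symmetric transfer matrix of the
isotropic model. The partition function on an $M\times N$ torus, $M$ even, is
$Z_{M,N}=\operatorname{tr}T(0)^M=Z_{N,M}$. Let
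\[
\rho(z)=\frac1{2\pi\cosh z},\qquad
\log\kappa=2\int_\R\rho(s)\log|\theta(s+i\pi)|\,ds .
\]
We write the absolute values of the eigenvalues of $T(0)$, with multiplicities, as
\[
\kappa^N\exp\bigl(-2\pi E_m(N,t)/N\bigr),\qquad E_1\le E_2\le\cdots,
\]
and set $E_m=+\infty$ for $m>\dim\mathcal H_N$. The {\em scaling limit} with sign
$\pm$ and size $R$ is
\begin{equation}\label{limit}
N\to\infty,\qquad \pm t\ge0,\qquad N|t|^{r/4}\to R,\qquad N|t|^{r/2}\to0 .
\end{equation}
The last condition is automatic if $R<\infty$.

\begin{thm}\label{main}
There are continuous functions $E_m^+:[0,\infty)\to\R$ and $E_m^-:[0,\infty]\to\R$,
$m\ge1$, such that in the limit \eqref{limit}
\[
E_m(N,t)\to E_m^\pm(R)\qquad\text{for all }m.
\]
If moreover $M/N\to\mu\in(0,\infty)$, then
\begin{equation}\label{Z}
\frac{Z_{M,N}}{\kappa^{MN}}\to\sum_me^{-2\pi\mu E_m^\pm(R)}
=\sum_me^{-2\pi E_m^\pm(\mu R)/\mu}<\infty .
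\end{equation}
\end{thm}

Thus for small $t<0$ the rescaled spectrum is asymptotically independent of $N$ in
two different ranges, $1\ll N\ll|t|^{-r/4}$ and $|t|^{-r/4}\ll N\ll|t|^{-r/2}$. The
functions $E_m^-$ describe the crossover between them.

To describe the limit, put
\begin{equation}\label{sources}
\begin{aligned}
X_0&=\exp(-e^{-z}-4R^2e^z),&X_{n+1}&=1&&\text{for the sign }+,\\
X_0&=\exp(-e^{-z}),&X_{n+1}&=\exp(-4R^2e^z)&&\text{for the sign }-,
\end{aligned}
\end{equation}
and consider on the real line the equations
\begin{equation}\label{tba}
\log X_j=\rho*\log(1+X_{j-1}X_{j+1}),\qquad j=1,\dots,n.
\end{equation}
In terms of the pseudo-energies $-\log(X_{j-1}X_{j+1})$, and after a shift of the
variable, these are the equations of \cite{Z2}. The product of mass and
circumference is $4R$.

\begin{thm}\label{ground}
For $0\le R<\infty$ the equations \eqref{tba} have a unique bounded positive
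solution, and $E_1^\pm(R)=-c^\pm(R)/12$, where
\[
c^\pm(R)=\frac6{\pi^2}\int_\R e^{-s}\log\bigl(1+X_0(s)X_2(s)\bigr)\,ds .
\]
The functions $c^\pm$ are strictly decreasing, and
\[
c^\pm(0)=c_r,\qquad c^+(\infty)=0,\qquad c^-(\infty)=c_{r-1}.
\]
\end{thm}

\begin{thm}\label{excited}
Let $0<R<\infty$ and $m\ge1$. There are entire functions $X_1,\dots,X_n$, real and
bounded on $\R$, such that
\[
X_j^+X_j^-=1+X_{j-1}X_{j+1},\qquad j=1,\dots,n,
\]
where $X_0$ and, up to sign, $X_{n+1}$ are given by \eqref{sources}, and
\[
E_m^\pm(R)=-\frac1{4\pi}\lim_{s\to-\infty}e^{-s}\log|X_1(s)|
-\frac{R^2}\pi\lim_{s\to+\infty}e^{s}\log|X_p(s)| .
\]
Here $p=1$ for $E^+_m$ and $p=n$ for $E_m^-$.
\end{thm}

\section{Normalized eigenvalues}\label{snorm}
For fixed $N$, both $T(0)$ and $\kappa$ are continuous in $t$, so we may assume
$t\ne0$. We return to the chain with $k$ pairs and allow complex $\beta$ with
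$|\beta|\le17\pi/32$.

We shall use the Poisson--Jensen formula for the strip $|y|\le\pi/2$. If $f$ is
holomorphic near the strip and $|f|$ has a real period, or if $f=\phi$, then for real $s$
\begin{equation}\label{PJ}
\log|f(s)|=\bigl(\rho*\log|f^+f^-|\bigr)(s)+\sum_a\log\Bigl|\tanh\frac{s-a}2\Bigr| .
\end{equation}
The sum is over the zeros of $f$ in the strip, and its terms are non-positive. Note
that $\int\rho=1/2$.

Let $h=\pi r$ if $t>0$ and $h=\pi r/2$ if $t<0$. The zeros of $\phi$ lie within
$17\pi/32$ of the lines $y\in h\Z$. On each of the remaining horizontal strips
choose a branch of $\log\phi$, and set
\[
\Phi(z)=\exp\int\rho(z-z')\log\phi(z')\,dz'.
\]
The integral is over a horizontal line in that strip with $|\im(z-z')|<\pi/2$. Thus
$\Phi$ is holomorphic and nonzero off the {\em bands}
$\operatorname{dist}(y,h\Z)\le\pi/32$. By the residue theorem, $\Phi^+\Phi^-=\phi$ if
no band separates the two arguments. The branches only affect signs. We choose them
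holomorphic in $\beta$, with $\Phi(\bar z)=\overline{\Phi(z)}$ for real $\beta$.

For an eigenvalue $(T_j)$ we define, away from the shifted bands,
\[
\La_j=\frac{T_j}{\Phi^{[j+1]}\Phi^{[-j-1]}},\qquad 0\le j\le n+1 .
\]
These functions again obey \eqref{R1} and \eqref{R2}. Translation by an element of
$\Gamma$ multiplies $\phi$ by the exponential of a linear function, and $\Phi$ by a
square root of it. So the $\La_j$ are $\Gamma$-periodic up to sign, and Theorem
\ref{fusion} gives
\begin{equation}\label{per}
\La_j(z+2\ell)=\pm\La_j(z)\quad(t>0),\qquad
\La_j(z+2\ell)=\pm\La_{n+1-j}(z)\quad(t<0).
\end{equation}
The functions $\La_1,\dots,\La_n$ are holomorphic for $|y|<31\pi/32$. For real
$|\beta|<\pi/2$ they extend to $|y|<3\pi/2-|\beta|$, because the zero-free strips of
$\phi$ are then wider. Put
\[
S_0(z)=\prod_j\tanh\frac{z-z_j}2,\qquad \nu=N-2k+2k\cos\beta .
\]
For $t>0$ let $S=\prod_{m\in\Z}S_0(z-2m\ell)$ and $S'=1$. For $t<0$ let $S$ and $S'$ be
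the same product over even and over odd $m$, respectively. Then, for $|y|<15\pi/32$,
\begin{equation}\label{Tsys}
\La_0=S,\qquad\La_{n+1}=\pm S',\qquad
\La_j^+\La_j^-=1+Y_j,\quad Y_j=\La_{j-1}\La_{j+1}.
\end{equation}
Indeed, the first equation is \eqref{PJ} for $\phi$ when $z$ and $|\beta|<\pi/2$ are
real, and it follows in general by continuation. The other two follow from Theorem
\ref{fusion}.

We note three consequences. First, $S^+S^-=S'^+S'^-=1$. Second, the continuation of
$\Phi$ upward across the band $|y|\le\pi/32$ is $\phi^-/\Phi^{[-2]}=S^-\Phi$. Third, let
\begin{equation}\label{G}
G=-\frac\nu{2\pi}\log|\La_1(0)| .
\end{equation}
At $\beta=0$ the values of $G$ are the $E_m(N,t)$. At $\beta=\pi/2$ each pair
contributes a factor $\pm\theta$ to $\Phi$. So, by Lemma \ref{pairs}(ii), the values of
$G$ are then the $E_m(N-2k,t)$, completed by $+\infty$.

We have $|\tanh(z/2)|\le\exp(-\cos y/\cosh s)$ for $|y|\le\pi/2$. For $|y|\le7\pi/16$
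each factor of $S_0$ coming from a pair is at most $\exp(C/\cosh s)$ in modulus. Hence
there are absolute constants $0<\varepsilon<1/20$ and $c>0$ such that, if
$k\le\varepsilon N$,
\begin{equation}\label{S1}
|S_0(z)|\le e^{-cN/\cosh s},\qquad |y|\le7\pi/16 .
\end{equation}
Moreover, for all $y$,
\begin{equation}\label{S2}
\log S_0(z)=-2\nu e^{\mp z}+O(Ne^{-3|s|}),\qquad \pm s\ge3 .
\end{equation}

\begin{lemma}\label{apriori}
Let $k\le\varepsilon N$. There is $C=C(r)$ such that every eigenvalue obeys
$|\La_j|\le C$ for $|y|\le7\pi/16$, and
\[
\log|\La_1(0)|\le\int\rho\,\log^+|1+Y_1|\le C/N .
\]
\end{lemma}

\begin{proof}
Let $a_j$ be the supremum of $\log^+|\La_j|$ on a horizontal line in this strip. Then
$a_0=a_{n+1}=0$ by \eqref{S1}. Formula \eqref{PJ}, centered on that line, gives
$2a_j\le\log2+a_{j-1}+a_{j+1}$. Hence $a_j\le\frac12j(n+1-j)\log2$. In particular
$|Y_1|\le Ce^{-cN/\cosh s}$, and the second claim follows from \eqref{PJ}.
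\end{proof}

In particular $E_m(N,t)\ge-C$ for all $N$ and $t$.

\section{The largest eigenvalue}\label{sground}
Here we prove Theorem \ref{ground}. We start with a comparison principle. For
uniqueness theorems for equations of this type see also \cite{HR}.

\begin{lemma}\label{comp}
Let $X_j,X_j'$, $0\le j\le n+1$, be bounded non-negative functions on $\R$. Suppose that
$X'$ obeys \eqref{tba}, that $X$ obeys it with $\le$ in place of $=$, and that
$X_j\le X_j'$ for $j=0,n+1$. Then $X_j\le X'_j$ for all $j$.
\end{lemma}

\begin{proof}
For $1\le j\le n$ we have $X'_j\ge1$, so $d_j=\sup\log^+(X_j/X_j')$ is finite. With
$d_0=d_{n+1}=0$ we get $2d_j\le d_{j-1}+d_{j+1}$. Hence all $d_j$ vanish.
\end{proof}

Call an eigenvalue {\em positive} if $\La_{n+1}=+S'$ and $\La_1,\dots,\La_n$ are positive
on $\R$ and have no zeros in $|y|\le\pi/2$. Take $k=N/2$. At $\beta=\pi/2$, Lemma
\ref{pairs}(ii) gives the eigenvalue $\La_1=2\cos(\pi/r)$. It is positive, with
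$\La_j=\sin\frac{(j+1)\pi}r/\sin\frac\pi r$.

Follow this eigenvalue continuously as $\beta$ decreases to $0$. Positivity is an open
condition, by periodicity. It is also closed. Indeed $S,S'\ge0$ on $\R$, so a positive
eigenvalue has $|\La_j^\pm|^2=1+Y_j\ge1$ on $\R$, and hence $|\La_j|\ge1$ in the whole
strip. Thus the homogeneous chain has a positive eigenvalue.

By \eqref{PJ} it solves \eqref{tba} with $X_0=S$, $X_{n+1}=S'$. The moduli of any other
eigenvalue obey the corresponding inequality. By Lemma \ref{comp} the positive
eigenvalue is the largest one, and it is even. Therefore
\[
E_1(N,t)=-\frac N\pi\int_0^\infty\rho\,\log(1+Y_1)\,ds .
\]
The functions $\La_j(s+\log2N)$ are bounded, and equicontinuous by \eqref{tba}. In the
limit \eqref{limit} with $R<\infty$, the shifted $S,S'$ tend to \eqref{sources}, by
\eqref{S2}. So every limit point solves \eqref{tba}, and it is unique by Lemma
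\ref{comp}. Since $N\rho(s+\log2N)$ tends to $e^{-s}/2\pi$ from below, \eqref{S1} and
dominated convergence give $E_1(N,t)\to-c^\pm(R)/12$.

By Lemma \ref{comp} the functions $X_1,\dots,X_n$ decrease with $R$, and they do so
strictly because $\rho>0$. Hence $c^\pm$ is strictly decreasing. Clearly
$c^+(\infty)=0$. For the sign $-$ and $R\to\infty$, the $X_j$ decrease to a solution with
$X_{n+1}=0$. Then $X_n=1$, so this is the solution for $R=0$ with $n-1$ in place of $n$.
It remains to show that $c^\pm(0)=c_{n+3}$ for every $n\ge1$.

This is the usual dilogarithm calculation \cite{Z2,KP}. Let $R=0$. Comparison with
translates shows that the $X_j$ increase with $s$. Their limits are constant solutions
of \eqref{tba}, so by Lemma \ref{comp}
\[
X_j(+\infty)=\frac{\sin((j+1)\pi/r)}{\sin(\pi/r)},\qquad
X_j(-\infty)=\frac{\sin(j\pi/(r-1))}{\sin(\pi/(r-1))}.
\]
Let $Y_j=X_{j-1}X_{j+1}$ and $L_j=\log(1+Y_j)$, with $L_0=L_{n+1}=0$. Then
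$\log Y_j=-\delta_{j1}e^{-s}+\rho*(L_{j-1}+L_{j+1})$. Insert this in
$\sum_j\int(L_j\,d\log Y_j-\log Y_j\,dL_j)$. The convolutions cancel by Fubini's theorem,
and what is left is $2\int e^{-s}L_1\,ds$. On the other hand, the $j$th integrand is
$-2\,d\mathcal L(1/(1+Y_j))$, where $\mathcal L$ is the Rogers dilogarithm. At
$\pm\infty$ we have $1+Y_j=X_j^2$. Now use $\mathcal L(1)=\pi^2/6$ and the identity
\cite{Ki}
\[
\sum_{j=2}^{p-2}\mathcal L\Bigl(\frac{\sin^2(\pi/p)}{\sin^2(j\pi/p)}\Bigr)
=\frac{\pi^2}6\cdot\frac{2(p-3)}p .
\]
We obtain $c^\pm(0)=1+\frac{2(r-4)}{r-1}-\frac{2(r-3)}r=c_r$. \qed

\section{Change of scale}\label{sscale}
Here we prove Theorem \ref{main}. We assume $k\le\varepsilon N$, $N$ large, and
\[
Ne^{-\ell}\le2R_0\quad\text{if }t>0,\qquad Ne^{-2\ell}\le1\quad\text{if }t<0 .
\]
An eigenvalue is called {\em $K$-low} if $|\La_1(0)|^N>e^{-K}$. Constants may depend on
$r$, $K$ and, if $t>0$, on $R_0$. The exponent $\delta>0$ depends only on $r$. In this
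section $\La_j$ denotes the continuation of $\La_j$ from the real axis.

We need three lemmas, whose proofs are in Sect.~\ref{sproofs}. The first two hold
for complex $\beta$.

\begin{lemma}\label{expansion}
For a $K$-low eigenvalue, $\La_1=\sigma e^\lambda$ for $|s|\le\log N-C$,
$|y|\le5\pi/8$, where $\sigma=\pm1$ and
\[
\lambda(z)=-\frac{2\pi}\nu\bigl(He^z+\bar He^{-z}\bigr)+O(N^{-3}e^{3|s|}).
\]
The two numbers $H,\bar H$ are defined by requiring the remainder to vanish at
$z=\pm1$. They are bounded.
\end{lemma}

Let $D=\min(\log N,\,2\ell-\log N)$. We shall work near a vertical line $s=x$, with a
small parameter $q$, in two cases:
\[
\text{(a)}\quad x=\pm D/2,\quad q=q_a=e^{-D};\qquad
\text{(b)}\quad t<0,\quad x=\ell,\quad q=q_b=e^\ell/N .
\]

\begin{lemma}\label{plateau}
Let $q$ be small enough. For a $K$-low eigenvalue there are real numbers
$\xi_1,\dots,\xi_n$, in a finite set depending only on $r$, such that
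$\La_j=\xi_j+O(q^\delta)$ for $|s-x|\le1$, $|y|\le5\pi/8$. If $\xi_j=0$, this holds for
$|y|\le9\pi/8$. No two consecutive $\xi_j$ vanish, $\xi_1\ne0$, and in case (b)
$\xi_n\ne0$.
\end{lemma}

Put $\beta=\frac\pi2\sin\zeta$, with $\zeta$ in the complex $\frac18$-neighborhood of
$[0,\pi/2]$. A dot denotes $\partial/\partial\zeta$. For fixed $\ell$, the eigenvalues form
a finite branched covering of this neighborhood, on which the $\La_j(z)$ are holomorphic.
By Lemma \ref{pairs}, all eigenvalues over real $\zeta$ are real on $\R$. The next lemma is
in the spirit of Bronshtein's theorem on hyperbolic polynomials \cite{Br}. The point is
that its constant does not depend on the number of sheets.

\begin{lemma}\label{deriv}
Let $f$ be holomorphic on the $(K+1)$-low part of the covering, and real over real
$\zeta$. Then $|\dot f|\le C\sup|f|$ along any analytic branch, at each $K$-low point
over $[0,\pi/2]$.
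\end{lemma}

The numbers $\sigma$ and $\xi_j$ are locally constant on the covering. If $g(z)$ is one
of the remainders in Lemmas \ref{expansion} and \ref{plateau}, we apply Lemma \ref{deriv}
to $g(z)+g(\bar z)$ and $i(g(z)-g(\bar z))$. Hence, for $\zeta\in[0,\pi/2]$, {\em these
remainder estimates may be differentiated in $\zeta$}. By Cauchy's inequality they may
also be differentiated in $z$. Similarly $\dot H$ and $\dot{\bar H}$ are bounded.

\medskip\noindent{\it A conserved two-form.}
Let $0<\zeta<\pi/2$, and consider a $K$-low eigenvalue that depends analytically on
$(\zeta,\ell)$. Let $\alpha_j=d\log\La_j$, a one-form in $\zeta,\ell,z$, with $\alpha_j=0$ if
$\La_j\equiv0$. Set
\[
\omega=\sum_{|i-j|=1}\alpha_i^+\wedge\alpha_j
=A\,d\zeta\wedge d\ell+B\,d\zeta\wedge dz+B'\,d\ell\wedge dz,
\]
where $0\le i,j\le n+1$. This is the two-form of a cluster algebra of type $A$
\cite{GSV}. Its invariance underlies the dilogarithm identities \cite{FS}. We have
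\[
\omega-\omega^-=\sum_{|i-j|=1}(\alpha_i^++\alpha_i^-)\wedge\alpha_j=0 .
\]
Indeed, the terms with a given $1\le i\le n$ add up to $d\log(1+Y_i)\wedge d\log Y_i=0$.
If $Y_i\equiv0$, or $\La_i\equiv0$, or $i=0,n+1$, then already $\alpha_i^++\alpha_i^-=0$.

Next, for $1\le i\le n$, the terms of $\omega$ containing $\alpha_i^+$ and those containing
$\alpha_i$ add up respectively to
\begin{equation}\label{reg}
\frac{d\La_i^+\wedge d\La_i^-}{Y_i}\qquad\text{and}\qquad
\frac{d\La_i^{[2]}\wedge d\La_i}{Y_i^+},
\end{equation}
unless $Y_i\equiv0$. At a zero of $\La_i^+$ we have $Y_i=-1$, and at a zero of $\La_i$ we
have $Y_i^+=-1$. So no term of $\omega$ contains two vanishing functions, and the zeros of
$\La_1,\dots,\La_n$ produce no poles. In the strip $-\pi/2\le y\le0$, the poles of $\omega$
come only from the zeros of $S,S'$ and $S^+,S'^+$. They lie on the lines $s\in2\ell\Z$.

Write $I_x(f)=\int_{x-i\pi/2}^xf\,dz$. As $\omega=\omega^-$, the integrals $I_x(A)$ and
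$I_x(B)$ are constant between these lines. Differentiating \eqref{per} gives
\[
B(z+2\ell)=B(z),\qquad A(z+2\ell)=A(z)-2B(z).
\]
So $J=I_x(B)$ is independent of $x\notin2\ell\Z$, and $I_x(A)-I_{-x}(A)=-2J$ for
$0<x<2\ell$.

On the line $s=0$, the function $A$ has poles only at $-i\beta$ and $i\beta-i\pi/2$. They
come from $\partial_\zeta\log S$ and $\partial_\zeta\log S^+$, and the sum of the residues is
\[
-ik\dot\beta\,\partial_\ell\bigl(\lambda(i\pi/2-i\beta)+\lambda(i\beta-i\pi/2)\bigr).
\]
Since $\dot\nu=-2k\dot\beta\sin\beta$, the residue theorem gives the exact identity
\begin{equation}\label{exact}
\frac{\dot\nu}\nu\,\partial_\ell\tilde G=-\frac J{2\pi^2},\qquad
\tilde G=-\frac{\nu}{4\pi\sin\beta}
\bigl(\lambda(i\pi/2-i\beta)+\lambda(i\beta-i\pi/2)\bigr).
\end{equation}
We have $\lambda(i\pi/2)+\lambda(-i\pi/2)=0$, because $S(0)=0$. So $\tilde G$ is regular
at $\beta=0$, and Lemma \ref{expansion} gives $\tilde G=H+\bar H+O(N^{-2})$, also for
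complex $\zeta$. By Lemma \ref{deriv}, for $\zeta\in[0,\pi/2]$,
\begin{equation}\label{GG}
\partial_\zeta\tilde G=\dot H+\dot{\bar H}+O(N^{-2}),\qquad \tilde G=G+O(N^{-2}).
\end{equation}

We now evaluate $J$ on the lines (a) and (b). Terms of $B$ containing a $\La_j$ with
$\xi_j=0$ are grouped as in \eqref{reg}. By Lemma \ref{plateau}, all terms are then
$O(q^\delta)$, except those with $\{i,j\}=\{0,1\}$ and, in case (b), those with
$\{i,j\}=\{n,n+1\}$. (In case (a) the derivatives of $\log S'$ are $O(q^{1/2})$.) For
$s=x>0$, \eqref{S2} and Lemma \ref{expansion} give
\[
\log\La_0=-2\nu e^{-z}(1+O(q)),\qquad \lambda=-\frac{2\pi}\nu e^z(H+O(q)),
\]
with remainders that may be differentiated. Thus each of the terms $(0,1)$ and $(1,0)$ of
$B$ equals
\[
-4\pi i\Bigl(\dot\nu\,\frac H\nu+\nu\,\partial_\zeta\frac H\nu\Bigr)+O(q)
=-4\pi i\dot H+O(q).
\]
Together they contribute $4\pi^2\dot H+O(q)$ to $J$. At $s=-x$ the same calculation gives
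$4\pi^2\dot{\bar H}+O(q)$. In case (b), by \eqref{per}, the terms $\{n,n+1\}$ at $s=\ell$
are the terms $\{0,1\}$ at $s=-\ell$. Averaging over the two lines in case (a), we obtain
\begin{align}
J&=2\pi^2(\dot H+\dot{\bar H})+O(q_a^\delta),\label{Ja}\\
J&=4\pi^2(\dot H+\dot{\bar H})+O(q_b^\delta)\qquad(t<0).\label{Jb}
\end{align}

Let $E_m^K=\min(E_m,K)$, for $K\ge1$.

\begin{proposition}\label{step}
Let $N'=N-2k$ with $k\le\varepsilon N$. The following estimates hold uniformly in $m$.

(i) If $t,t'$ have the same sign and $N|t|^{r/4}=N'|t'|^{r/4}=R\le R_0$, then
\[
|E_m^K(N,t)-E_m^K(N',t')|\le C(K,R_0)\,N^{-\delta}.
\]

(ii) If $t<0$, then
\[
|E_m^K(N,t)-E_m^K(N',t)|\le C(K)\bigl((N|t|^{r/4})^{-\delta}+(N|t|^{r/2})^\delta\bigr).
\]
\end{proposition}

\begin{proof}
The levels are bounded below, so we may assume that the right-hand sides are small.
Let $\zeta$ go from $0$ to $\pi/2$, with $\ell=\log(\nu/R)$ in (i) and with $\ell$ constant
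in (ii).

The eigenvalues are analytic in $(\zeta,\ell)$ outside a proper analytic subset. By
continuity we may perturb $t$, and so assume that our path meets this subset in finitely
many points. Label the eigenvalues continuously along the path. As long as $G\le K+1$, an
eigenvalue is $4\pi(K+2)$-low.

In case (i), \eqref{exact}, \eqref{GG} and \eqref{Ja} show that the derivative of
$\tilde G$ along the path is
\[
\partial_\zeta\tilde G+\frac{\dot\nu}\nu\,\partial_\ell\tilde G
=O(q_a^\delta)=O(N^{-\delta}).
\]
In case (ii) we have $q_a=N|t|^{r/2}$ and $q_b=(N|t|^{r/4})^{-1}$. Subtracting \eqref{Ja}
from \eqref{Jb} gives $\partial_\zeta\tilde G=O(q_a^\delta+q_b^\delta)$.

By \eqref{GG}, $\min(G,K)$ changes by at most the stated amount along every branch. The
same then holds for the ordered values. At the two endpoints these are the levels to be
compared, as noted after \eqref{G}.
\end{proof}

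\noindent{\it Proof of Theorem \ref{main}.}
Any two large lengths are joined by steps as in Proposition \ref{step}, with
$k=\lfloor\varepsilon N\rfloor$ except in the last step. The errors are bounded by a
geometric series.

Thus (i) shows that $E_m^K$, as a function of $R=N|t|^{r/4}$, converges uniformly on
$[0,R_0]$, with error $O(N^{-\delta})$. The point $R=0$ is included by continuity.
Likewise (ii) gives, for $t<0$ and large $N'\le N$,
\begin{equation}\label{IR}
|E_m^K(N,t)-E_m^K(N',t)|\le C\bigl((N'|t|^{r/4})^{-\delta}+(N|t|^{r/2})^\delta\bigr).
\end{equation}
Taking $N'|t|^{r/4}$ close to a large fixed number, we get convergence and continuity at
$R=\infty$. Since $K$ is arbitrary, the limits $E_m^\pm(R)$ exist and are continuous, with
values in $(-\infty,+\infty]$.

The same estimates bound the number of levels $\le1$. Take $K=2$, and fix $N_0$ so large
that the total error in (i) is less than $1/2$. If $m>\dim\mathcal H_{N_0}$, then
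$E_m(N_0,\cdot)=+\infty$. Hence $E_m(N,t)>3/2$ for $N\ge N_0$ and $N|t|^{r/4}\le R_0$. For
$t<0$ and $R_0$ large, \eqref{IR} then gives $E_m(N,t)>1$ for all larger $N$ with
$N|t|^{r/2}$ small. So along a sequence \eqref{limit}, the number of $m$ with
$E_m(N',t)\le1$ is bounded, uniformly in $N'\le N$.

Let $\hat Z_{M,N}=\kappa^{-MN}Z_{M,N}=\sum_me^{-2\pi ME_m(N,t)/N}$. We bound it by an
argument borrowed from \cite{HKS}. Let $N\ge6$ and $N'=2\lceil N/4\rceil$. Separating the
levels $\le1$, we get
\[
\hat Z_{N,N}\le C+e^{-2}\hat Z_{N',N},\qquad
\hat Z_{N',N}=\hat Z_{N,N'}\le C+\hat Z_{N',N'} .
\]
The same holds at all smaller lengths. By induction $\hat Z_{M',M'}\le C$ for all
$M'\le N$, and so $\hat Z_{M',N}=\hat Z_{N,M'}\le Ce^{CN/M'}$. Choose
$M'\le\min(N,M/2)$ comparable to $N$. Then the levels above $K$ contribute
$O(e^{-\pi KM/N})$ to $\hat Z_{M,N}$. In particular the number of levels below any $K$ is
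bounded, and the convergence in \eqref{Z} follows. The equality in \eqref{Z} is
$Z_{M,N}=Z_{N,M}$.

Finally, by Theorem \ref{ground} the second sum in \eqref{Z} is at least
$\exp(\pi c^\pm(R)/6\mu)$ for $\mu\le1$. It is therefore unbounded as $\mu\to0$. So the
first sum has infinitely many nonzero terms, and all $E_m^\pm(R)$ are finite. \qed

\section{Proofs}\label{sproofs}
It remains to prove Lemmas \ref{expansion}--\ref{deriv} and Theorem \ref{excited}. Unless
stated otherwise, $\La_j$ again denotes the piecewise defined function of
Sect.~\ref{snorm}. For $j=1$, the relation \eqref{R1} reads
\begin{equation}\label{two}
\La_1^+\La_1^-=\begin{cases}1+S\La_2,&|y|\le7\pi/16,\\
S^{[\mp2]}+\La_2,&9\pi/16\le\pm y\le3\pi/4.\end{cases}
\end{equation}
In both cases the value of $S$ that occurs has modulus at most $1$.

\medskip\noindent{\it Proof of Lemma \ref{expansion}.}
{\it Step 1: a lower bound.} Let $a$ run over the zeros of $\La_1$ in $|y|\le\pi/2$, and
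put
\[
P(s)=\bigl(\rho*\log^-|1+Y_1|\bigr)(s)
+\sum_a\operatorname{artanh}\frac{\cos\im a}{\cosh(s-\re a)}\ge0 .
\]
By \eqref{PJ}, $\log|\La_1|=\rho*\log^+|1+Y_1|-P$ on $\R$. Since the eigenvalue is low,
Lemma \ref{apriori} gives $P(0)\le C/N$.

So zeros with $|\im a|\le\pi/4$ have $|\re a|\ge\log N-C$. The same holds for zeros with
$\pi/4\le|\im a|\le7\pi/8$, by \eqref{S1}, because $Y_1=-1$ at $a\mp i\pi/2$. Choose
$L=\log N-C_1$, with $C_1$ so large that:
\begin{itemize}
\item $\La_1$ has no zeros for $|s|\le L+4$, $|y|\le7\pi/8$;
\item $|Y_1|\le1/2$ for $|s|\le L+4$, $|y|\le7\pi/16$;
\item $L+4\le\ell$ if $t>0$, and $L+4\le2\ell$ if $t<0$.
\end{itemize}
For $|s|\le L+3$, termwise comparison gives $P(s)\le Ce^{|s|}P(0)\le C$. Harnack's
inequality for $C-\log|\La_1|$ now yields
\begin{equation}\label{lower}
|\La_1|\ge1/C,\qquad|s|\le L+3,\quad|y|\le\pi/4 .
\end{equation}

{\it Step 2: an upper bound on the elliptic curve.} Let $\mathcal O$ be the union of the
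$\Gamma$-translates of the two rectangles $|s|\le L+1$, $|y\pm\pi|\le\pi/8$. Let $d(s)$ be
the distance from $s$ to $[-L-1,L+1]+2\ell\Z$.

The function $\log|\Phi^{[2]}\Phi^{[-2]}|$ is harmonic off the bands around
$y\in\pm\pi+h\Z$. Outside $\mathcal O$, its branches continue across each band and differ
by a translate of $\pm\log|S|$. By \eqref{S2}, this difference and its gradient are
$O(e^{-d(s)})$. Interpolate between the branches with a fixed cutoff in $y$, within
$\pi/16$ of the center of the band. We get a function $V$ such that $v=\log|T_1|-V$ is
$\Gamma$-periodic and
\[
\Delta v\ge-Ce^{-d(s)}\qquad\text{outside }\mathcal O .
\]
Away from the interpolation zones $v=\log|\La_1|$. Inside them this holds up to $O(1)$,
for either continuation of $\La_1$.

The Green potential of $e^{-d(s)}$ in the complement of $\mathcal O$ is uniformly bounded.
Indeed, for Brownian motion the expected integral of $e^{-d}$ until the set $d=0$ is
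reached is at most $C\int_0^\infty xe^{-x}dx$. From that set, $\mathcal O$ is hit within
unit time with probability at least $1/C$, and we iterate. Hence
\[
v_*:=\sup\max(v,0)\le C+\sup_{\partial\mathcal O}\max(v,0).
\]
On $\partial\mathcal O$ we solve \eqref{two} for one factor and bound the other from below
by \eqref{lower}. On the vertical sides we use the continuation of the first line of
\eqref{two}, where $S^{\pm1}=O(1)$. This gives
\[
v_*\le C+\sup\{\log^+|\La_2|:\ |s|\le L+1,\ |y|\le5\pi/8\}.
\]

Now consider the rectangle $|s|\le L+2$, $0\le y\le3\pi/4$. For $y\le7\pi/16$ we have
$|\La_2|\le C$ by Lemma \ref{apriori}. On the rest of its boundary, $|\La_1^-|\le C$ and
$|\La_1^+|\le Ce^{v_*}$, so $|\La_2|\le Ce^{v_*}$ by \eqref{two}. Seen from a point with
$|s|\le L+1$, $y\le5\pi/8$, the bottom side has harmonic measure at least an absolute
constant $c_0>0$. The lower half plane is treated in the same way. Thus
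$v_*\le C+(1-c_0)v_*$. We conclude that
\begin{equation}\label{wide}
v\le C\ \text{ outside }\mathcal O,\qquad
|\La_2|\le C\ \text{ for }|s|\le L+2,\ |y|\le3\pi/4 .
\end{equation}

{\it Step 3: the expansion.} By \eqref{lower}, \eqref{wide} and Harnack's inequality,
$\La_1'/\La_1$ is bounded for $|s|\le L$, $|y|\le3\pi/4$. Choose $\sigma$ and a branch
$\lambda=\log(\sigma\La_1)$ so that $\lambda^++\lambda^-$ is the principal value of
$\log(1+Y_1)$. Then $\lambda$ is bounded in this region.

Let $y_0\in\{0,\pm\pi/4\}$, $|y-y_0|\le3\pi/8$ and $|s|\le L-1$. Apply Cauchy's formula with
kernel $1/\sinh(z'-z)$ to the rectangle $|\re z'|\le L$, $|\im z'-y_0|\le\pi/2$. The
horizontal sides combine to
\[
\int_{-L+iy_0}^{L+iy_0}\rho(z-z')\log(1+Y_1(z'))\,dz' .
\]
Here and on the vertical sides, for $\pm\re z'\ge0$, the kernel is a constant multiple of
$e^{\pm(z-z')}$, up to $O(|e^{\pm3(z-z')}|)$. We have $e^{-L}=O(1/N)$, and
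\[
\int_0^\infty e^{-jx}e^{-cN/\cosh x}dx=O(N^{-j}),\qquad j=1,3 .
\]
So $\lambda$ has an expansion of the stated form, with bounded coefficients. Evaluating it
at $z=\pm1$ shows that, for each $y_0$, these coefficients differ from $H,\bar H$ by
$O(N^{-2})$. This difference is absorbed in the remainder. \qed

\medskip\noindent{\it Proof of Lemma \ref{plateau}.}
We work over the interval $|s-x|\le\frac14\log(1/q)$, where $e^{|s|}/N\le q^{1/4}$. By
Lemma \ref{expansion}, \eqref{S1} and \eqref{Tsys},
\begin{equation}\label{near}
\La_1=\sigma+O(q^{1/4})\quad(|y|\le7\pi/8),\qquad S=O(q^{1/4})\quad(|y|\le7\pi/16).
\end{equation}

In case (b) put $h'=h=\pi r/2$. By $\Gamma$-periodicity, the picture near $y=h$ is the same
as near $y=0$, with $s$ replaced by $s-2\ell$.

In case (a) put $h'=\pi r$. If $t<0$, we replace $\Phi$ in $0<|y|<\pi r$ by its continuation
across the bands $y=\pm h$, away from the real axis. By \eqref{S2} this changes $\Phi$ by
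factors $\pm(1+O(q^{1/4}))$.

In both cases call $z$ {\em outer} if $\operatorname{dist}(y,h'\Z)\ge9\pi/8$. At outer
points $\La_1$ is bounded by \eqref{wide}, and it is $i\pi r$-periodic up to $O(q^{1/4})$.
Let
\[
\Sigma_j=\{y:\ \pi/8\le(j+1)\pi/2\pm y\le h'-\pi/8\ \text{ for both signs}\}.
\]
On $\Sigma_j$, the function $\La_j$ is its own continuation from the real axis. The second
line of \eqref{two} remains valid for $y\in\Sigma_2$ with $\pm y\ge5\pi/8$. With
\eqref{near} it gives
\begin{equation}\label{glue}
\sigma\La_2=\La_1^\pm+O(q^{1/4}),\qquad y\in\Sigma_2,\quad\pm y\ge5\pi/8 .
\end{equation}

Remove from the cylinder $\C/i\pi r\Z$ each strip $|y-y_0|<9\pi/8$, $y_0\in h'\Z$. Insert in
its place the strip $|y-y_0|<5\pi/8$, carrying the function $\sigma\La_2$, where $\sigma$
is the sign of $\La_1$ near $y_0$. We get a cylinder of circumference $p=\pi(r-1)$ in case
(a), and $p=\pi(r-2)$ in case (b). By \eqref{wide} and \eqref{glue}, a partition of unity
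in $y$ joins these functions and the outer $\La_1$ to a bounded smooth function $f$ with
$\bar\partial f=O(q^{1/4})$.

Apply the Cauchy--Pompeiu formula with kernel $\frac\pi p\coth\frac\pi p(z'-z)$, at points
with $|s-x|\le1$. The area integral is $O(q^{1/4}\log(1/q))$. On each boundary circle the
kernel is constant up to $O(q^{\pi/2p})$. Hence $f=\xi+O(q^\delta)$ for a bounded constant
$\xi$.

Define polynomials by $U_0=1$, $U_1=\xi$, $U_{j+1}=\xi U_j-U_{j-1}$. We claim that
\[
\La_j=\sigma U_{j-1}(\xi)+O(q^\delta),\qquad |s-x|\le1,\quad y\in\Sigma_j,\quad
1\le j\le n+1 .
\]
This is known for $j=1,2$. Let $j\ge2$ and $y\in\Sigma_{j+1}$, and suppose that
$y+(j-2)\pi/2\ge\pi/8$. Then \eqref{R2} reads
\[
\La_{j+1}=\La_1^{[j]}\La_j^--\La_{j-1}^{[-2]} .
\]
Here $z+ij\pi/2$ is outer, $y-\pi/2\in\Sigma_j$ and $y-\pi\in\Sigma_{j-1}$, which gives the
induction step. The other sign in \eqref{R2} treats the mirror condition. This leaves only
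$j=2$, $|y|<\pi/8$, where we use $\La_3=(\La_2^+\La_2^--1)/\La_1$. The claim is proved.

On the real axis, $\La_{n+1}=\pm S'$ is $\pm1+O(q^{1/4})$ in case (a), and $O(q^{1/4})$ in
case (b). So, with a smaller $\delta$, we may replace $\xi$ by a root of
$U_n^2-1=U_{n-1}U_{n+1}$ in case (a), and of $U_n$ in case (b). These roots are real. Put
$\xi_j=\sigma U_{j-1}(\xi)$. Consecutive $U_j$ have no common root, which gives the
non-vanishing statements. Finally, $\Sigma_j$ contains $|y|\le7\pi/8$ for $1\le j\le n$, and
$|y|\le11\pi/8$ for each $j$ for which $\xi_j$ can vanish. \qed

\medskip\noindent{\it Proof of Lemma \ref{deriv}.}
We may assume $\sup|f|=1$. The function $w=\La_1(0)^N$ is holomorphic on the whole
covering. It is bounded by Lemma \ref{apriori}, and real over real $\zeta$. The maximum of
$|\im w|$ over a fiber is therefore a bounded continuous subharmonic function of $\zeta$
that vanishes on the real axis. Hence $|\im w|\le C|\im\zeta|$ on all sheets, within
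distance $1/16$ of $[0,\pi/2]$.

Let $\zeta_0$ and $w_0$ be the values at the given point, and put $b=e^{-K}<w_0$. Choose a
disc around $\zeta_0$, of radius $1/C$, over which $|\im w|\le b/10$. On this disc let
\[
g(\zeta)=\max\Bigl(0,\ \max\bigl(|\im f|-22\,b^{-2}\re(w-w_0)^2\bigr)\Bigr).
\]
The inner maximum is over the points of the fiber with $|w-w_0|<b/2$. These points are
$(K+1)$-low.

Where $|w-w_0|\ge b/3$ we have $\re(w-w_0)^2\ge b^2/11$, so the expression is at most $-1$.
Thus sheets entering or leaving the region do not affect $g$, and $g$ is continuous and
subharmonic. It is at most $2$ and vanishes on the real axis, so $g\le C|\im\zeta|$ near
$\zeta_0$. On the given branch, at $\zeta=\zeta_0+i\epsilon$, we have
$|\im f|=|\epsilon\dot f|+O(\epsilon^2)$ and $(w-w_0)^2=O(\epsilon^2)$. Letting
$\epsilon\to0$ gives $|\dot f|\le C$. \qed

\medskip\noindent{\it Proof of Theorem \ref{excited}.}
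Take $k=0$, and an eigenvalue with $G=E_m(N,t)$. By Theorem \ref{main} it is $K$-low for a
fixed $K$. Let $z-\log2N$ range over a compact set. Since $0<R<\infty$, \eqref{S2} shows
that all continuations of $\Phi$ across bands differ there by factors bounded above and
below.

So the continuation of $\La_1$ from the real axis is bounded on this set. Outside
$\mathcal O$ this follows from \eqref{wide}, and inside $\mathcal O$ from \eqref{two},
\eqref{lower} and \eqref{wide}. By \eqref{R2} the continuations of all $\La_j$ are bounded
as well.

By Montel's theorem, a subsequence of $\La_j(z+\log2N)$ converges to entire functions
$X_j$, and we may assume that $H$ and $\bar H$ converge. The $X_j$ are real and bounded on
$\R$, and the functional equations follow from \eqref{Tsys} and \eqref{S2}. Lemma
\ref{expansion} and \eqref{per} give
\begin{align*}
\log|X_1(s)|&=-4\pi He^s+O(e^{3s}),&&s\to-\infty,\\
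\log|X_p(s)|&=-\pi R^{-2}\bar He^{-s}+O(e^{-3s}),&&s\to+\infty .
\end{align*}
Since $G=H+\bar H+O(N^{-2})$, the formula for $E_m^\pm(R)$ follows. \qed

\end{document}
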